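# The sharp gap dependence in the quantum adiabatic theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let a twice differentiable Hamiltonian with spectral gap $g$ be traversed in time $T$, and let $M$ be the total variation of its derivative. We prove that the adiabatic error for the ground state is at most $15M/(2Tg^2)$. This establishes the folklore inverse-square law, with no logarithm and no assumption on the shape of the gap. For the gap above the $k$-th level, we show that the worst-case adiabatic time is of exact order $Mg^{-2}\log(1+\min\{k,M/g\})$. The inverse-square law is therefore false for highly excited states, even for linear interpolations. Finally, the ground state of a linear interpolation can always be followed in time $O(g^{-3/2}\log g^{-1})$ with a suitable schedule, and the exponent $3/2$ is optimal.

## 1. Introduction

A *path* is a family $H(s)$, $0\le s\le1$, of self-adjoint operators such that $H(0)$ is bounded below and $H(s)-H(0)$ is bounded and $C^2$ in norm. Its evolution with running time $T$ solves $iU'=THU$, $U(0)=1$. Put
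$$M=\|H'(0)\|+\|H'(1)\|+\int_0^1\|H''(s)\|\,ds .$$
For an affine path (a linear interpolation), $M=2\|H(1)-H(0)\|$. Unless stated otherwise, $C$ and $c$ denote positive absolute constants.

How slowly must the system be driven when its gap $g$ is small? Adiabatic theorems can survive the loss of the gap, for example under singular perturbations (Joye [1]) or for embedded eigenvalues [2], but these results do not determine the time scale. The traditional answer, used in adiabatic quantum computation since [3], is $T\gg\|H'\|/g^2$. Resonant driving shows that some control of $H''$ is also needed [4].

### Previous results

- Jansen, Ruskai and Seiler [5] bound the error for an isolated eigenvalue with instantaneous gap $\gamma(s)$ by
$$\frac1T\left(\frac{\|H'(0)\|}{\gamma(0)^2}+\frac{\|H'(1)\|}{\gamma(1)^2}+\int_0^1\Big(\frac{\|H''\|}{\gamma^2}+\frac{7\|H'\|^2}{\gamma^3}\Big)ds\right).\tag{1}$$
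This gives $T=O(g^{-3})$ for $C^2$ paths.
- Elgart and Hagedorn [6] obtain $T=O(g^{-2}|\log g|^{6\alpha})$ for switching paths of Gevrey class $\alpha>1$. The recent preprint [7] improves this to $O(g^{-2}|\log g|^{\alpha})$ for ground-state tracking and includes analytic paths, $\alpha=1$. To my knowledge this is the best general bound, even for affine paths.
- The bound $O(g^{-2})$, and better bounds for adapted schedules, are known under assumptions on the measure of the set where the gap is small [5, 8, 9].
- Chiang, Xu and Somma [10] reach cost $g^{-2}$ by randomized evolution and about $g^{-3/2}$ by fixed-point search. Neither method is coherent adiabatic evolution.

### New results

**Theorem 1 (ground states).** Let $E(s)=\inf\sigma(H(s))$ and suppose that $\sigma(H(s))\subset\{E(s)\}\cup[E(s)+g,\infty)$ for all $s$. Let $P(s)$ be the ground-state projection, of any rank. Let $W'=[P',P]W$, $W(0)=1$, and put
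$$\mathcal E(s)=\big\|\big(U(s)-e^{-iT\int_0^sE}\,W(s)\big)P(0)\big\|.$$

(a) For all $s\in[0,1]$ and $T>0$,
$$\mathcal E(s)\le\frac{15}{2}\,\frac{M}{Tg^2}.$$

(b) If $\gamma(s)<\infty$ is the instantaneous gap, then $\mathcal E(1)\le C\mathcal M/T$, where
$$\mathcal M=\frac{\|H'(0)\|}{\gamma(0)^2}+\frac{\|H'(1)\|}{\gamma(1)^2}+\int_0^1\frac{\|H''\|+|E''|}{\gamma^2}\,ds .$$

Part (b) replaces the cubic term of (1) by $|E''|/\gamma^2$. For affine paths $\int|E''|\le M$, whatever the gap.

Now consider an arbitrary gap. Suppose that $\mu(s)$ is continuous and that $(\mu(s)-g/2,\mu(s)+g/2)$ contains no spectrum of $H(s)$. Let $P(s)$ be the spectral projection below $\mu(s)$, let $k\in\mathbb N\cup\{\infty\}$ be its rank, and put
$$e(T)=\sup_s\|U(s)P(0)U(s)^*-P(s)\|.$$
The projection onto an isolated eigenvalue or band is a difference of two such projections.

**Theorem 2 (any gap).** With $\kappa=Tg^2/M$,
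$$e(T)\le \frac C\kappa+C\min\{k^4,\,M/g\}\,e^{-c\kappa}.$$

Thus the time $g^{-2}\log g^{-1}$ suffices for every gap of every $C^2$ path. The logarithm cannot be removed.

**Theorem 3 (excited states).** Let $N\ge2$ and $0<g\le N^{-7}$. There is an affine path of real symmetric $(N+1)\times(N+1)$ matrices, with $\|H(s)\|\le2$ and $\|H'\|=1$, that has the following property. It has a simple eigenvalue, always at distance at least $g$ from the others, whose unit eigenvector $\chi(s)$ satisfies
$$|\langle\chi(1),U(1)\chi(0)\rangle|\le \frac{C\log N}{N}\qquad\text{for all }0<T\le\frac{\log N}{2\pi g^2}.$$

Let $T_*(k,M,g)$ be the infimum of the times $T_0$ such that $e(T)\le1/4$ for all $T\ge T_0$ and all paths with rank $k$, gap at least $g$, and variation at most $M$.

**Corollary 4 (the sharp law).** If $M/g$ exceeds an absolute constant, then for all $1\le k\le\infty$,
$$c\,\frac{M}{g^2}\log\big(1+\min\{k,M/g\}\big)\le T_*(k,M,g)\le C\,\frac{M}{g^2}\log\big(1+\min\{k,M/g\}\big).$$

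One may also vary the speed. A *schedule* of duration $T$ is a continuous map $\varsigma:[0,T]\to[0,1]$ with $\varsigma(0)=0$ and $\varsigma(T)=1$. The corresponding evolution is generated by $H(\varsigma(t))$.

**Theorem 5 (optimal schedules).**

(a) Let $H$ be a bounded affine path as in Theorem 1, with $M\ge g$, and let $0<\delta<1$. There is an increasing schedule of duration
$$T\le\frac Cg\Big(\sqrt{M/g}+\sqrt{\log(2/\delta)}\Big)\log\frac{2M}{g\delta}$$
whose evolution $U$ satisfies $\|UP(0)U^*-P(1)\|\le\delta$.

(b) For arbitrarily small $g$ there is an affine path of matrices with $\|H(s)\|\le2$, $M=4$, and a simple ground state with gap at least $g$, for which every schedule achieving final overlap at least $1/2$ has duration $T\ge cg^{-3/2}$.

The schedule in (a) is built from the ground-state energy $E(s)$, so it is not by itself an algorithm. Parts (a) and (b) match only up to a logarithm.

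These results also apply in the setting of Joye [1], namely $i\varepsilon U_\varepsilon'=(H_0+\varepsilon H_1)U_\varepsilon$, where the unbounded term $\varepsilon H_1$ may destroy the gap $g$ of $H_0$. Let $U_1$ be the propagator of $H_1$. As in [1, §1.2], $U_1^*U_\varepsilon$ is the evolution of $\tilde H=U_1^*H_0U_1$ with $T=1/\varepsilon$. Whenever $\tilde H$ is a path, with variation $\tilde M$, Theorems 1 and 2 apply to it. In particular, the leakage out of the ground state of $H_0$ is at most $15\varepsilon\tilde M/(2g^2)$.

## 2. Ground states: proof of Theorem 1

Put $K=H-E\ge0$ and $Q=1-P$, and let $R=K^{-1}Q$ be the reduced resolvent. By the Riesz formula, $P$, $E$ and $R$ are $C^2$. Differentiating $KP=0$ once and twice gives
$$PK'P=0,\qquad P'P=-RK'P,\qquad PK''P=2PK'RK'P.\tag{2}$$
In particular $|E'|\le\|H'\|$. Define
$$m=\|H''\|-E'',\qquad \beta=\|R^{1/2}K'P\|.$$
Then $K''\le m$, and (2) gives
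$$0\le 2\beta^2\le m,\qquad\int_0^1m\le M.\tag{3}$$
This use of $E''$ comes from [10], where it bounds the length of the ground-state path.

The new ingredient is a bound on the whole operator $K'$ relative to $K$. It says that low-lying levels cannot move quickly for long, since they would otherwise cross below the ground state. It is an integrated operator version of Glaeser's inequality for nonnegative functions [11].

**Lemma 6.** There is a continuous function $a\ge0$ such that, as quadratic forms,
$$\pm K'(s)\le a(s)\,(K(s)+g),\qquad\int_0^1a^2\le \frac{2M}{g}.$$

*Proof.* Put $\lambda_0=\|H'(0)\|-E'(0)$ and $\lambda_1=\|H'(1)\|+E'(1)$. Both are nonnegative, and
$$K'(0)\le\lambda_0,\qquad -K'(1)\le\lambda_1,\qquad\lambda_0+\lambda_1+\int_0^1 m=M.$$
Let $w_+$ solve the Riccati equation
$$w_+'=m/g-w_+^2,\qquad w_+(0)=\lambda_0/g.$$
Since $m\ge0$, the solution is nonnegative and exists on $[0,1]$. Integrating the equation gives $\int w_+^2\le(\lambda_0+\int m)/g$.

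For a unit vector $\phi$ in the form domain, put $f=\langle\phi,K\phi\rangle\ge0$ and $w=f'/(f+g)$. Then $w(0)\le w_+(0)$ and
$$w'=\frac{f''}{f+g}-w^2\le \frac mg-w^2 .$$
Hence $(w-w_+)'\le-(w+w_+)(w-w_+)$, and so $w\le w_+$. As $\phi$ is arbitrary, $K'\le w_+(K+g)$.

Reversing time gives $-K'\le w_-(K+g)$ with $\int w_-^2\le(\lambda_1+\int m)/g$. Take $a=\max\{w_+,w_-\}$. ∎

For later use, note that integrating $|(\log(f+g))'|\le a$ gives, with $G=K(s)+g$,
$$\|G^{-1/2}(K(t)-K(s))G^{-1/2}\|\le\exp\Big|\int_s^ta\Big|-1.\tag{4}$$

**Proof of (a).** We start from Kato's integration by parts [12]. The operator $\Phi=WP(0)$ satisfies $P\Phi=\Phi$ and $\Phi'=-RK'\Phi$. Put
$$X=R^2K'\Phi,\qquad \Psi=\Phi-iX/T.$$
Then $\Psi$ maps into the domain of $K$, and $i\Psi'-TK\Psi=X'/T$. Duhamel's formula gives
$$T\mathcal E(s)\le\|X(0)\|+\|X(s)\|+\int_0^s\|X'\|.\tag{5}$$
Using $R'=-RK'R+PK'R^2+R^2K'P$ and $PK'P=0$, we find
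$$X'=\big(R^2K''-RK'R^2K'-2R^2K'RK'+PK'R^3K'\big)\Phi .$$

Let $\alpha=\|R^{1/2}K'R^{1/2}\|$. Since $RK'P=RH'P$ and $RK''P=RH''P$,
$$\|X\|\le\frac{\|H'\|}{\gamma^2},\qquad
\|X'\|\le\frac{\|H''\|}{\gamma^2}+\frac{3\alpha\beta}{\gamma^{3/2}}+\frac{\beta^2}{\gamma^2},\tag{6}$$
where $\gamma\ge g$. Lemma 6 gives $\alpha\le a\|R^{1/2}(K+g)R^{1/2}\|\le2a$. By Cauchy–Schwarz and (3),
$$\int_0^1\frac{3\alpha\beta}{g^{3/2}}\le\frac{6}{g^{3/2}}\Big(\frac{2M}g\Big)^{1/2}\Big(\frac M2\Big)^{1/2}=\frac{6M}{g^2},
\qquad\int_0^1\frac{\beta^2}{g^2}\le\frac M{2g^2}.$$
The remaining terms of (5) total at most $M/g^2$, because $\|H'(s)\|\le\|H'(1)\|+\int_s^1\|H''\|$. This proves (a).

**Proof of (b).** The gap $\gamma$ is Lipschitz, with $|\gamma'|\le2\|H'\|$. We first show that $\gamma''\le2m$ in the sense of distributions.

Let $\phi\in\operatorname{Ran}Q(s)$ be a unit vector in the form domain, and let $f(t)=\langle\phi,K(t)\phi\rangle$. Uniformly in $\phi$ and $s$,
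$$f(s\pm h)\ge\gamma(s\pm h)\big(1-h^2\|P'(s)\|^2-o(h^2)\big),$$
$$f(s+h)+f(s-h)\le2f(s)+h^2m(s)+o(h^2).$$
Taking the infimum over $\phi$ gives $\gamma''\le m+2\gamma\|P'\|^2$. The claim follows because $\gamma\|P'\|^2=\gamma\|RK'P\|^2\le\beta^2\le m/2$.

Integrating $(\gamma'/\gamma^2)'=\gamma''/\gamma^2-2\gamma'^2/\gamma^3$ now yields $\int\gamma'^2/\gamma^3\le\mathcal M$.

Repeat the proof of Lemma 6 with $w=f'/(f+\gamma)$. Almost everywhere,
$$w'\le\frac m\gamma-w^2+\frac{|w\gamma'|}{\gamma}\le b-\frac{w^2}2,\qquad b=\frac m\gamma+\frac{\gamma'^2}{2\gamma^2}.$$
So $w\le w_+$, where $w_+'=b-w_+^2/2$ and $w_+(0)=2\|H'(0)\|/\gamma(0)$. Dividing this equation by $\gamma$ and integrating by parts gives
$$\int\frac{w_+^2}{2\gamma}\le\int\frac b\gamma+\frac{w_+(0)}{\gamma(0)}+\int\frac{w_+|\gamma'|}{\gamma^2}\le C\mathcal M+\int\frac{w_+^2}{4\gamma}.$$
Together with the time-reversed estimate, this gives $\int\alpha^2/\gamma\le C\mathcal M$. Also $\int\beta^2/\gamma^2\le\mathcal M$ by (3). Now (5), (6) and Cauchy–Schwarz prove (b). ∎

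## 3. Two tools

### 3.1 Almost invariant subspaces

The next lemma treats an analytic Hamiltonian plus a $C^2$ remainder. Its first step is a form of the superadiabatic iteration of Nenciu [13] and Joye–Pfister [14]. The second step handles the remainder at a cost proportional to its $W^{2,1}$ norm, independently of the length of the time interval.

Let $J$ be a compact interval and $\Omega=\{z\in\mathbb C:\operatorname{dist}(z,J)<1\}$. Let $A$ be a continuous family of bounded self-adjoint operators on $J$. A *regular pair* for $A$ consists of holomorphic maps $p:\Omega\to\mathcal B(\mathcal H)$ and $L:\Omega\to\mathcal B(\mathcal B(\mathcal H))$, both bounded by some $\Lambda\ge1$, with the following properties on $J$. The operator $p$ is an orthogonal projection commuting with $A$, and with $q=1-p$,
$$LY=q(LY)p,\qquad[A,LY]=qYp\qquad\text{for all }Y.$$
For $\tau\in J$ put
$$d(\tau)=\sup_{|z-\tau|<1}\|p(z)-p(\tau)\|,\qquad
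\rho(\tau)=\sup_{|z-\tau|\le1/2}\big(\|(Lp')'(z)\|+\|p'(z)\|^2\big).$$
In this subsection constants depend only on $\Lambda$. Cauchy's estimates give $\rho\le Cd\le C$.

**Lemma 7.** There is $c_0>0$ such that the following holds for $0<\eta\le c_0$. Let $V$ be self-adjoint and $C^2$ on $J$, with $\|V\|\le c_0$ and $\|V'\|\le1$. Let $U$ be a unitary solution of $i\eta U'=(A+V)U$. Then there is a $C^1$ family of orthogonal projections $\Pi$ on $J$ such that

1. $\|\Pi-p\|\le C(\eta d+\|V\|+\eta\|V'\|)$;
2. $\|[A+V,\Pi]\|\le C\eta$;
3. $\|(U^*\Pi U)'\|\le Ce^{-c/\eta}\rho+C\eta\nu$, where $\nu=\|V\|+\|V'\|+\|V''\|$.

*Proof. Step 1: the analytic part.* Put $\Theta(X)=p'+X'+Xp'X$ and $n=\lfloor1/(16\Lambda\eta)\rfloor$. Define holomorphic functions on $\Omega$ by
$$X_0=0,\qquad X_{j+1}=i\eta L\Theta(X_j),\qquad\Delta_j=\Theta(X_j)-\Theta(X_{j-1}).$$
Fix $\tau\in J$. For $1\le j\le n$, let $\|\cdot\|_j$ be the supremum norm on the disc of radius $\frac12-\frac{j-1}{4n}$ about $\tau$. Then $\|X_1\|_1\le C\eta d$ and $\|\Delta_1\|_1\le C\eta\rho$.

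We have $X_{j+1}-X_j=i\eta L\Delta_j$. As long as the iterates have norm at most $1$, Cauchy's estimate gives
$$\|\Delta_{j+1}\|_{j+1}\le(4n+C)\eta\Lambda\|\Delta_j\|_j\le\tfrac12\|\Delta_j\|_j$$
for small $\eta$. By induction the iterates stay bounded by $C\eta d\le1$. Hence, on the disc of radius $1/4$,
$$\|X_n\|\le C\eta d,\qquad\|\Theta(X_{n-1})\|\le C,\qquad\|\Delta_n\|\le C2^{-n}\rho.\tag{7}$$

*Step 2: the remainder.* Let $\operatorname{dist}(z,J)<1/4$ and let $B$ be an operator with $\|B\|<r$. Consider the map
$$Y\mapsto L\big[-(q-X)B(p+X)+i\eta(Xp'X-X_np'X_n)\big],\qquad X=X_n+Y,$$
with all coefficients evaluated at $z$. For small $r$ and $\eta$, it maps the unit ball into itself and contracts distances by a factor $1/2$.

Its fixed point $F(z,B)$ is a uniform limit of holomorphic iterates, so it is holomorphic in $(z,B)$. Moreover $\|F\|\le1$ and $F(z,0)=0$. On $J\times\{\|B\|\le r/2\}$, the derivatives of $F$ of order at most three are therefore bounded by $C$, while $F$, $\partial_zF$ and $\partial_z^2F$ are $O(\|B\|)$.

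For small $c_0$ we may define on $J$
$$Y_1=F(\tau,V),\qquad S=-i\eta\,qY_1'p,\qquad Y_2=F(\tau,V+S).$$
The chain rule and $\|V'\|\le1$ give $\|Y_1'\|\le C(\|V\|+\|V'\|)$ and $\|Y_1''\|\le C\nu$. Consequently
$$\|Y_2\|\le C(\|V\|+\eta\|V'\|),\qquad\|(Y_2-Y_1)'\|\le C(\|S\|+\|S'\|)\le C\eta\nu.\tag{8}$$

*Step 3: the projection.* Let $X=X_n+Y_2$, so that $X=qXp$. Then $Z=p+X$ is idempotent. Let $\Pi=Z(1+X^*X)^{-1}Z^*$ be the orthogonal projection onto its range. Since $\|\Pi-p\|\le C\|X\|$, claim 1 follows from (7) and (8).

Note that $(q-X)S(p+X)=S$. The equations defining $X_n$ and $Y_2$ therefore give
$$\begin{aligned}(1-Z)(A+V)Z&=[A,X]+(q-X)V(p+X)\\
&=i\eta\,q\big[\Theta(X_{n-1})+Y_1'+Xp'X-X_np'X_n\big]p .\end{aligned}\tag{9}$$
This is $O(\eta)$. Since $Z\Pi=\Pi$ and $(1-\Pi)(1-Z)=1-\Pi$, claim 2 follows.

Let $\mathcal D=i\eta\,\partial_\tau-[A+V,\cdot\,]$. This is a derivation, and $i\eta(U^*\Pi U)'=U^*(\mathcal D\Pi)U$. Differentiating $X=qXp$ gives $X'=-p'X+qX'p+Xp'$, and hence $(1-Z)Z'Z=q\Theta(X)p$. Combining this with (9),
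$$(1-Z)(\mathcal DZ)Z=i\eta\,q\big[\Delta_n+(Y_2-Y_1)'\big]p.\tag{10}$$

The operator $\mathcal D\Pi$ is skew-adjoint and off-diagonal with respect to $\Pi$. Its norm therefore equals that of $(1-\Pi)(\mathcal D\Pi)\Pi$. Applying $\mathcal D$ to $Z=\Pi Z$ shows that
$$(1-\Pi)(\mathcal D\Pi)\Pi=(1-\Pi)(1-Z)(\mathcal DZ)Z\,\Pi .$$
Claim 3 follows from (7), (8) and (10). ∎

### 3.2 Smoothing under a form bound

Let $\varphi(u)=(2\pi)^{-1/2}e^{-u^2/2}$ and $\bar\varphi(u)=\sup_{|z|\le1}|\varphi(u+z)|\le Ce^{-u^2/4}$. Convolution of a bounded function with $\varphi$ is entire, and $\int\varphi(z-u)\,du=1$ for every complex $z$.

Let $K(u)$, $u\in\mathbb R$, be a bounded continuous self-adjoint family with $0\in\sigma(K(u))\subset\{0\}\cup[1,\infty)$. Put $B=K*\varphi$ and
$$\omega(\tau)=\int\bar\varphi(u-\tau)\,\|G^{-1/2}(K(u)-K(\tau))G^{-1/2}\|\,du,\qquad G=K(\tau)+1.$$
With integrals over the circle $|\zeta|=1/2$, define
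$$\mathbf p=-\frac1{2\pi i}\oint(B-\zeta)^{-1}d\zeta,\qquad
\mathbf LY=-\frac1{2\pi i}\oint(B-\zeta)^{-1}(1-\mathbf p)Y\mathbf p\,(B-\zeta)^{-1}d\zeta .$$

**Lemma 8.** There is an absolute $\omega_0>0$ such that the following holds when $\omega=\omega(\tau)\le\omega_0$.

On $|z-\tau|<1$, the functions $\mathbf p$ and $\mathbf L$ are holomorphic. They differ by at most $C\omega<1$ from the same expressions with $K(\tau)$ in place of $B(z)$. For real $z$, $\mathbf p(z)$ is the spectral projection of $B(z)$ below $1/2$, and the corresponding spectrum lies in $(-1/2,1/2)$. On $|z-\tau|\le1/2$,
$$\|\mathbf p'\|+\|\mathbf L'\|\le C\omega,\qquad\|\mathbf p''\|\le C(\omega^2+\|B''\|).\tag{11}$$

*Proof.* Put $D(z)=G^{-1/2}(B(z)-K(\tau))G^{-1/2}$, so that $\|D\|\le\omega$ on the unit disc about $\tau$. We have
$$(B-\zeta)^{-1}=G^{-1/2}\big[(K(\tau)-\zeta)G^{-1}+D\big]^{-1}G^{-1/2}.$$
Here $\|G^{-1/2}\|\le1$ and $\|G(K(\tau)-\zeta)^{-1}\|\le4$. A Neumann series gives holomorphy and the $C\omega$ bound.

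For real $z$ we have $B(z)\ge K(\tau)-\omega G\ge-\omega$, which identifies $\mathbf p$. On the smaller disc, $\|D'\|\le2\omega$ by Cauchy's estimate, and $\|D''\|\le\|B''\|$. Differentiating the resolvent formula gives (11). ∎

For real $z$, the residue theorem gives $[B,\mathbf LY]=(1-\mathbf p)Y\mathbf p$.

## 4. Proof of Theorem 2

**Reductions.** We may assume that $M>0$ and that $P$ is neither $0$ nor $1$.

We may also assume that $H$ is bounded. To see this, replace $H(0)$ by $\min\{H(0),n\}$ and keep $H(s)-H(0)$ fixed. As $n\to\infty$, the resolvents converge in norm, uniformly in $s$. For large $n$ the gap is at least $g/2$ and the rank is still $k$. The projections converge in norm, and the evolutions converge strongly by the Dyson series. The estimate passes to the limit.

Let $\theta\in(0,1/2)$ be a small absolute constant, and rescale:
$$N=\frac M{\theta g},\qquad J=[0,N],\qquad h(\tau)=\frac{H(\tau/N)}g,\qquad\eta=\frac1{\theta\kappa}.$$
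The equation becomes $i\eta U'=hU$, and the gap is at least $1$. Extend $h$ by constants outside $J$. Then $\|h'\|\le\theta$, and the distributional derivative $h''$ is a measure of total variation $\theta$. We may assume that $\eta$ is small, since otherwise the theorem follows from $e(T)\le1$.

**Splitting the Hamiltonian.** Let $\mu_0(\tau)$ be $1/2$ plus the top of the spectrum of $h(\tau)$ on $\operatorname{Ran}P$. This function is $\theta$-Lipschitz. Put
$$A=(h-\mu_0)*\varphi,\qquad V=h-h*\varphi .$$
Then $A+V$ differs from $h$ by a scalar, which only changes the phase of $U$.

Clearly $\|V\|\le C\theta$ and $\|V'\|\le2\theta$. The function $\psi(u)=-\int_{|u|}^\infty(t-|u|)\varphi(t)\,dt$ satisfies $\psi''=\delta_0-\varphi$, so $V=h''*\psi$. Since $\psi,\psi'\in L^1$ and $\psi''$ is a finite measure,
$$\int_J(\|V\|+\|V'\|+\|V''\|)\le C.\tag{12}$$

For $|z-\tau|<1$ we have $\|A(z)-(h-\mu_0)(\tau)\|\le C\theta$. For small $\theta$ it follows that $\|(A(z)-iy)^{-1}\|\le C/(1+|y|)$ for real $y$. Define
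$$p=\frac12-\frac1{2\pi}\,\mathrm{p.v.}\!\int_{\mathbb R}(A-iy)^{-1}dy,\qquad
LY=-\frac1{2\pi}\int_{\mathbb R}(A-iy)^{-1}qYp\,(A-iy)^{-1}dy.$$
This is a regular pair for $A$, with an absolute bound $\Lambda$ that does not depend on small $\theta$. On the real axis, $p$ is the negative spectral projection of $A$, and $\|p-P\|\le C\theta$. In particular $p$ has rank $k$.

**Applying Lemma 7.** Fix $\theta$ so small that Lemma 7 applies and that its first claim gives $\|\Pi-P\|\le1/2$ for small $\eta$. The two spectral parts of $h$ lie on opposite sides of a gap of length $1$. The standard bound for the Sylvester equation and claim 2 therefore give
$$\|[P,\Pi]\|\le\|[h,\Pi]\|\le C\eta.$$
Any two orthogonal projections satisfy $[P,\Pi]^*[P,\Pi]=(P-\Pi)^2-(P-\Pi)^4$. Hence $\|\Pi-P\|\le C\eta$. Integrating claim 3 and using (12), we get
$$e(T)\le C\eta+Ce^{-c/\eta}\int_J\rho .\tag{13}$$
Since $\rho\le C$, we have $\int_J\rho\le CM/g$. It remains to show that $\int_J\rho\le Ck^4$ when $k$ is finite.

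**The bound in terms of the rank.** On the exterior power $\bigwedge^k\mathcal H$, let $d\Gamma(Y)$ be the sum of $Y$ acting on each factor. We use the standard bounds $\|d\Gamma(Y)\|\le k\|Y\|$ and $\|d\Gamma(Y)\|\le\|Y\|_1$, where $\|\cdot\|_1$ is the trace norm.

The operator $d\Gamma(h)$ has a simple ground state, the Slater determinant of $\operatorname{Ran}P$, with gap at least $1$. Let $E$ be its energy and put $K=d\Gamma(h)-E$. Lemma 6, rescaled to $J$, gives a function $a$ with $\int a^2\le2k$. Set $a=0$ outside $J$. Also $\|K'\|\le2k$, and by (3) the measure $K''$ has total variation at most $Ck$ on $\mathbb R$.

Use the notation of §3.2 for this $K$, and put $I=|\int_\tau^ua|$. By (4),
$$\|G^{-1/2}(K(u)-K(\tau))G^{-1/2}\|\le\min\{e^I-1,\,2k|u-\tau|\}\le2k(1+|u-\tau|)I.$$
Minkowski's inequality and $B''=K''*\varphi$ now give
$$\int\omega^2\le Ck^2\int a^2\le Ck^3,\qquad\int\sup_{|z-\tau|\le1/2}\|B''(z)\|\,d\tau\le Ck.\tag{14}$$

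Suppose that $\omega(\tau)\le\omega_0$. For real $z$ with $|z-\tau|<1$, the operator $B(z)$ equals $d\Gamma(A(z))$ plus a scalar. By Lemma 8, $\mathbf p(z)$ has rank one, so it projects onto the Slater determinant of $\operatorname{Ran}p(z)$. Therefore
$$(1-\mathbf p)\,d\Gamma(Y)\,\mathbf p=d\Gamma(qYp)\,\mathbf p,\qquad\mathbf L\,d\Gamma(Y)=d\Gamma(LY)\,\mathbf p.$$
For every rank-one operator $O$ and every bounded $Y$, it follows that
$$\operatorname{Tr}(Op)=\operatorname{Tr}\big(d\Gamma(O)\,\mathbf p\big),\qquad
\operatorname{Tr}(O\,LY)=\operatorname{Tr}\big(d\Gamma(O)\,\mathbf L\,d\Gamma(Y)\big).\tag{15}$$

The operators $\mathbf p$ and $\mathbf L\,d\Gamma(Y)$ have rank at most one throughout the disc. Their first and second difference quotients have rank at most three. They are thus holomorphic in trace norm, and the trace norms of their first two derivatives are at most three times the operator norms. So (15) extends to the disc by analyticity. Differentiating it and using (11), we obtain on $|z-\tau|\le1/2$
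$$\|p'\|\le C\omega,\qquad\|L'\|\le Ck\omega,\qquad\|p''\|\le C(\omega^2+\|B''\|).$$
Consequently
$$\rho(\tau)\le Ck\,\omega(\tau)^2+C\sup_{|z-\tau|\le1/2}\|B''(z)\|.$$
If $\omega(\tau)>\omega_0$, this inequality holds trivially because $\rho\le C$. By (14), $\int_J\rho\le Ck^4$. Together with (13), this proves Theorem 2. ∎

## 5. The logarithm is necessary

We build a level that passes through $N$ avoided crossings and loses amplitude irreversibly at each. The model is a nearest-neighbour version of a Landau–Zener grid [15].

On $\mathbb C^{N+1}$, with basis $|0\rangle,\dots,|N\rangle$, put
$$b_j=|j\rangle\langle j+1|+|j+1\rangle\langle j|,\qquad b=\sum_{j=0}^{N-1}b_j,\qquad b_{-1}=b_N=0.$$

**Lemma 9.** Let $D=\operatorname{diag}(d_i)$ be real and let $0<v\le1/16$. Suppose that $d_j$ is at distance at least $1$ from all other entries, except possibly one entry $d_{j'}$ with $j'=j\pm1$. Match the entries of $D$ with the eigenvalues of $D+vb$ in increasing order. Then the eigenvalue matched with $d_j$ is at distance at least $v$ from all the others.

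*Proof.* By Weyl's inequality, each eigenvalue is within $2v$ of its entry. This suffices unless $|d_j-d_{j'}|<5v$.

In that case the block on $\{j,j'\}$ has eigenvalues at least $2v$ apart. They are at distance at least $1/2$ from the spectrum of the complementary block. An off-diagonal block of norm at most $v$, between Hermitian blocks whose spectra are $1/2$ apart, moves each eigenvalue by at most $2v^2$ [16]. Finally, $2v-4v^2\ge v$. ∎

**Proof of Theorem 3.** For $0\le x\le N$ put
$$d_j(x)=(-1)^j(x-j),\qquad v=Ng\le N^{-6},\qquad h(x)=D(x)+vb,$$
and let $H(s)=h(Ns)/N$. In the variable $x$ the equation is $i\varepsilon U'=hU$, with $\varepsilon=N^2/T$. Put
$$\lambda=v^2/\varepsilon=Tg^2\le\frac{\log N}{2\pi}.$$

*The level.* Follow the entry $d_j(x)$, where $j$ is the integer nearest to $x$. It satisfies the hypothesis of Lemma 9. At $x=j+\frac12$ it passes from $d_j$ to $d_{j+1}$, and the other of these two entries lies on the same side of it before and after. Its position in increasing order is therefore constant.

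The matching eigenvalue of $H$ is simple, with gap at least $v/N=g$. Its eigenvectors at the two ends are $|0\rangle+O(v)$ and $|N\rangle+O(v)$. It suffices to bound $|\langle N|U(N,0)|0\rangle|$.

Fix $0\le j<N$ and write
$$y=x-j-\tfrac12,\qquad w=\sqrt v,\qquad\Pi_j=\sum_{i>j}|i\rangle\langle i|,\qquad\xi=\sqrt v\,(1+N\lambda).$$

*Away from crossing $j$.* Let $S_1=-vb_j/(d_j-d_{j+1})$. Then $[D,S_1]=-v[b,\Pi_j]$ and $\|S_1\|=v/(2|y|)$.

The commutator $[b,S_1]$ has at most four nonzero entries. They join sites $i$ and $i+2$, for which $|d_i-d_{i+2}|=2$. Hence $[D,S_2]=-v[b,S_1]$ has a solution $S_2$ equal to $v^2/y$ times a constant matrix of norm at most $C$. Thus
$$[h,\Pi_j+S_1+S_2]=v[b,S_2]=O(v^3/|y|).$$
Integrate the derivative of $U^*(\Pi_j+S_1+S_2)U$ over an interval $[x_1,x_2]$ on which $|y|\ge w$. This gives
$$\|[U(x_2,x_1),\Pi_j]\|\le C\Big(\frac vw+\frac{Nv^3}{\varepsilon w}\Big)=C\xi.\tag{16}$$

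*At crossing $j$.* On the window $|y|\le w$, let $U_j$ be the evolution generated by $h-v(b_{j-1}+b_{j+1})$. The two removed bonds join entries at distance at least $1$. So there is a matrix $S$ with
$$[D,S]=v(b_{j-1}+b_{j+1}),\qquad\|S\|+\|S'\|\le Cv.$$
In the derivative of $U_j^*(1+S)U$ the terms of order $v/\varepsilon$ cancel, leaving $O(v+v^2/\varepsilon)$. The two propagators across the window therefore satisfy
$$\|U-U_j\|\le C(v+w\lambda)\le C\xi.\tag{17}$$

The evolution $U_j$ preserves the spans of $\{i<j\}$, $\{j,j+1\}$ and $\{i>j+1\}$. On the middle block its generator is $\pm y\sigma_z+v\sigma_x$, up to a scalar. The Landau–Zener formula [17] states that, for this generator, the probability of passing from one basis vector to the other over $[-\ell,\ell]$ tends to $1-e^{-\pi\lambda}$ as $\ell\to\infty$.

For this two-level system, the argument for (16) works with $S_2=0$. It shows that the tails $|y|\ge w$ change the modulus of the amplitude by $O(v/w)$, uniformly in $\ell$ and $\varepsilon$. Hence, across the window,
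$$|\langle j+1|U_j|j\rangle|=\sqrt{1-e^{-\pi\lambda}}+O(v/w).\tag{18}$$

*Combining the crossings.* Let $\psi(x)=U(x,0)|0\rangle$ and $x_j^\pm=j+\frac12\pm w$. Put $r_j=\|\Pi_j\psi(x_j^+)\|$ and $r_{-1}=1$. Applying (16) to $\Pi_j$ on $[0,x_j^-]$, and to $\Pi_{j-1}$ on $[x_{j-1}^+,x_j^-]$ when $j\ge1$, gives
$$\|\Pi_j\psi(x_j^-)\|\le C\xi,\qquad|\langle j|\psi(x_j^-)\rangle|\le r_{j-1}+C\xi .$$
By (17) and (18),
$$r_j\le\sqrt{1-e^{-\pi\lambda}}\;r_{j-1}+C\xi.$$
Since $e^{-\pi\lambda}\ge N^{-1/2}$, iteration and a last use of (16) give
$$|\langle N|\psi(N)\rangle|\le(1-N^{-1/2})^{N/2}+CN\xi\le \frac{C\log N}N.\qquad∎$$

**Proof of Corollary 4.** The upper bound follows from Theorem 2, because $\min\{k^4,M/g\}\le(1+\min\{k,M/g\})^4$.

For the lower bound, rescale so that $M=2$, and put $N=\min\{k-1,\lfloor g^{-1/7}\rfloor\}$. Suppose first that $N$ exceeds a suitable absolute constant $N_0$. Then Theorem 3 gives overlap at most $1/2$ at $T=\log N/(2\pi g^2)$.

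The projection onto $\chi$ is the difference of the spectral projections below its two adjacent gaps. One of these must have $e(T)\ge\sqrt3/4>1/4$. Adding decoupled levels at energy $-3$ raises its rank to exactly $k$. Since $\log N$ is comparable to $\log(1+\min\{k,2/g\})$, the lower bound follows.

If $N\le N_0$ and $g$ is small, then $k\le N_0+1$, and it suffices to show $T_*\ge g^{-2}$. Take $H(s)=(s-\frac12)\sigma_z+\frac g2\sigma_x$, padded to rank $k$ in the same way. Apply (18) with $v=g/2$, $w=1/2$ and $\varepsilon=g^2$. It gives $e(g^{-2})\ge e^{-\pi/8}-O(g)>1/4$. ∎

## 6. Schedules: proof of Theorem 5

**(a)** The idea is to move at a speed inversely proportional to the function $a$ of Lemma 6, and then to smooth the schedule. For a small absolute constant $\theta$, put
$$\tau(s)=\theta^{-1}\int_0^s(1+a),\qquad N=\tau(1).$$
By Cauchy–Schwarz and Lemma 6, $N\le C\sqrt{M/g}$.

Let $s_0:[0,N]\to[0,1]$ be the inverse function, extended by constants to $\mathbb R$. Let $s_1=s_0*\varphi$, which is increasing with values in $(0,1)$. Apply §3.2 to
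$$K(u)=\frac{H(s_0(u))-E(s_0(u))}g.$$
Because $H$ is affine, $B(\tau)$ equals $H(s_1(\tau))/g$ plus a scalar.

By (4), if $\theta$ is small then for every real $\tau$
$$\omega(\tau)\le\int\bar\varphi(u)\,(e^{\theta|u|}-1)\,du\le\omega_0.$$
Since $K$ is constant on each side of $[0,N]$, we also have $\omega(-n)+\omega(N+n)\le Ce^{-n^2/8}$ for $n>0$.

By Lemma 8, $(\mathbf p,\mathbf L)$ is a regular pair for $B$ on $J=[-n,N+n]$, with an absolute bound. For real $\tau$, the operator $B(\tau)$ has a ground-state gap of at least $1$. Its spectrum in $(-1/2,1/2)$ is therefore just the ground-state energy, and $\mathbf p(\tau)=P(s_1(\tau))$. At the two ends of $J$, Lemma 8 bounds $d$, and the distance from $\mathbf p$ to $P(0)$ or $P(1)$ respectively, by $Ce^{-n^2/8}$.

Run the schedule $s_1$ over $J$ with physical time $t=\tau/(\eta g)$. Up to a phase, the equation is $i\eta U'=BU$. Lemma 7 with $V=0$ gives
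$$\|UP(0)U^*-P(1)\|\le Ce^{-n^2/8}+C(N+2n)e^{-c/\eta}.$$
Choose $n=C_1\sqrt{\log(2/\delta)}$ and $1/\eta=C_1\log(2M/(g\delta))$, with $C_1$ large enough that the right side is at most $\delta/2$. The duration $(N+2n)/(\eta g)$ then satisfies the stated bound.

Finally, join the ends of the schedule to $0$ and $1$ by very short linear ramps. Since $H$ is bounded, these add an arbitrarily small error.

**(b)** Fix a small absolute constant $v\le1/16$. On $\mathbb C^{N+1}$ take
$$H(s)=N^{-2}\Big(\sum_{j=0}^N(j^2-2sNj)\,|j\rangle\langle j|+vb\Big).$$
Then $\|H(s)\|\le2$ and $M=4$. Up to a scalar, the diagonal entries in parentheses are $(j-Ns)^2$. The smallest of them satisfies the hypothesis of Lemma 9, so the ground state is simple with gap at least $g=v/N^2$. For small $v$, the ground states at $s=0$ and $s=1$ are within $1/8$ of $|0\rangle$ and $|N\rangle$. A final overlap of at least $1/2$ therefore requires $|\langle N|U|0\rangle|\ge1/4$.

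The position operator $\hat x=\sum_jj\,|j\rangle\langle j|$ satisfies $\|[H(s),\hat x]\|\le2g$ for every $s$. Starting from $|0\rangle$, its expectation at time $T$ is thus at most $2gT$, whatever the schedule. On the other hand, $|\langle N|U|0\rangle|\ge1/4$ forces this expectation to be at least $N/16$. Hence
$$T\ge\frac N{32g}=\frac{\sqrt v}{32}\,g^{-3/2}.\qquad∎$$
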